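\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\demi}{\tfrac{1}{2}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\od}{{\rm od}}

\title[Failure of lens rigidity with hyperbolic trapping]{Non-injectivity of the X-ray transform and failure of lens rigidity with hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for surfaces with strictly convex boundary, hyperbolicity of the trapped set implies neither injectivity of the geodesic X-ray transform nor lens rigidity. Our examples form an open set of metrics, on the disk and on surfaces of every genus. For each of them the X-ray transform on functions has an infinite dimensional kernel, and the lens data determine neither the conformal class nor the metric within its conformal class. The proof rests on a Liouville theorem for fiberwise holomorphic first integrals in the presence of conjugate points, which gives a tame right inverse for the linearized conjugacy equation.
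\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth compact connected surface with strictly convex boundary, $\pi:SM\to M$ its unit tangent bundle and $\varphi_t$ the geodesic flow, with generator $X$. For a vector $v$ based on $\pl M$ and pointing inside, let $\ell(v)\in(0,\infty]$ be the time at which its geodesic leaves $M$. The \emph{lens data} of $g$ are the function $\ell$ and the scattering map $v\mapsto\varphi_{\ell(v)}(v)$, defined where $\ell(v)<\infty$. The lens rigidity problem asks whether they determine $g$ up to a diffeomorphism fixing $\pl M$. Its linearization in a conformal class is the injectivity problem for the X-ray transform
\[ I_0f(v)=\int_0^{\ell(v)}f(\pi(\varphi_t(v)))\,dt,\qquad \ell(v)<\infty .\]

For \emph{simple} surfaces, Mukhometov \cite{Mu} proved that $I_0$ is injective and that the data determine the conformal factor, and Pestov-Uhlmann \cite{PeUh} recovered the conformal class. Simplicity excludes two phenomena, trapped geodesics and conjugate points, and each of them has since been allowed separately.

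The \emph{trapped set} $K\subset SM$ is the set of vectors whose geodesic stays in $M$ for all $t\in\rr$. It is called \emph{hyperbolic} if over $K$ there is a continuous invariant splitting $T(SM)=\rr X\oplus E_s\oplus E_u$, where $d\varphi_t|_{E_s}$ and $d\varphi_{-t}|_{E_u}$ decay exponentially as $t\to+\infty$, uniformly on $K$. Almost every geodesic then has finite length \cite[Prop. 2.4]{Gu}. Guillarmou \cite{Gu} proved that among oriented surfaces with hyperbolic trapped set and no conjugate points, $I_0$ is injective and the scattering map determines the conformal class. Local lens rigidity in negative curvature is due to Ceki\'c-Guillarmou-Lefeuvre \cite{CGL}. In the other direction, conjugate points allow singularities of $f$ to cancel in $I_0f$, as shown by Monard-Stefanov-Uhlmann \cite{MSU}. They do not destroy uniqueness when $K=\emptyset$: Stefanov \cite{St} recently proved that all non-trapping surfaces with strictly convex boundary are lens rigid and have injective X-ray transform.

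These results leave open whether hyperbolicity of $K$ is sufficient, with no assumption on conjugate points. The counterexamples that we know of say nothing about this. Those to lens rigidity contain a piece of a surface of revolution and have a trapped set of positive measure (see Croke-Kleiner \cite{CrKl} and Croke-Herreros \cite{CrHe}). A flat cylinder produces a kernel for $I_0$, but its closed geodesics are not hyperbolic. We prove that the answer is negative, and that the failure is stable under perturbation of the metric.

\begin{theo}\label{main}
Let $M$ be a compact connected oriented surface with non-empty boundary, which has genus $0$ or at least three boundary components. There is a non-empty $C^\infty$-open set of metrics $g$ on $M$ with strictly convex boundary and hyperbolic trapped set, each of which has the following properties.

1) The kernel of $I_0$ in $C_c^\infty(M^\circ)$ is infinite dimensional.

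2) For each $n\in\nn$ there is a smooth family $f_a\in C_c^\infty(M^\circ)$, defined for small $a\in\rr^n$ and with $f_0=0$, such that the metrics $e^{2f_a}g$ all have the same lens data, and no two of them are isometric by a diffeomorphism fixing $\pl M$.

3) There are metrics arbitrarily close to $g$, equal to $g$ near $\pl M$ and with the same lens data, which are not conformal to $g$ by any diffeomorphism fixing $\pl M$.
\end{theo}

In particular two isotropic sound speeds on the disk can have the same lens data although the boundary is strictly convex and almost every ray escapes. Our construction does not cover surfaces of positive genus with one or two boundary components.

The mechanism is localized in a part of $M$. We call \emph{bulb} a smoothly embedded closed disk $N\subset M^\circ$ such that
\begin{equation}\label{bulb}
\begin{split}
&1)\ \pl N \textrm{ is strictly concave, seen from }N,\\
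&2)\ \textrm{each maximal geodesic of } N^\circ \textrm{ contains a pair of conjugate points.}
\end{split}
\end{equation}
A spherical cap larger than a hemisphere is an example, and \eqref{bulb} is an open condition on the metric (Lemma \ref{open}). A function on $SM$ is called even or odd according to its parity under $v\mapsto-v$.

\begin{theo}\label{flex}
Let $N$ be a bulb in a compact surface $(M,g)$, with or without boundary, and let $U\subset M^\circ$ be an open neighborhood of $N$.

1) Each even $h\in C^\infty(SM)$ supported in $SN$ can be written $h=Xu-\pi^*f$, with $u\in C_c^\infty(SU)$ and $f\in C^\infty(M)$ supported in $N$. The functions $f$ which occur for $h=0$ form an infinite dimensional space.

2) Let $n\in\nn$. For all $C^\infty$-small symmetric $2$-tensors $k$ supported in $N$ and all small $a\in\rr^n$, there is $f_{k,a}\in C^\infty(M)$ supported in $N$ such that the geodesic flows of $g$ and $e^{2f_{k,a}}(g+k)$ are conjugate by a smooth diffeomorphism equal to the identity outside $SU$. The map $(k,a)\mapsto f_{k,a}$ is smooth, injective in $a$, and $f_{0,0}=0$.
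\end{theo}

Any metric can be modified in a small disk so as to contain a bulb. Since the conformal group of a closed surface has dimension at most $6$, taking $n=7$ shows that on every closed surface there is an open set of metrics which are not determined by the smooth conjugacy class of their flow. Particular metrics with this property were constructed in \cite{CrKl}.

Let us describe the proof. Conjugate points make the equation $Xu-\pi^*f=h$ solvable modulo a compact error. The obstructions to solving it exactly are even first integrals with zero average on the fibers, and the commutation property of the Hilbert transform found in \cite{PeUh} turns them into fiberwise holomorphic first integrals. These form an algebra, a fact used by Paternain-Salo-Uhlmann \cite{PSU} to prove injectivity on Anosov surfaces. On a bulb this algebra is finite dimensional, and therefore trivial. The nonlinear statement follows from the Nash-Moser theorem, in the spirit of Guillemin's construction of Zoll metrics \cite{Gui}; see also \cite{LLUZ} for the realization of local return maps near the round sphere. To obtain Theorem \ref{main}, we place a bulb in a non-trapping surface with concave boundary and attach thin, strongly curved necks. Hyperbolicity is then checked as in the anti-integrable limit of Aubry-Abramovici \cite{AuAb}.

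\section{Preliminaries}
\subsection{Geometry of $SM$ and hyperbolicity}
Over an oriented part of $M$, let $R_\theta$ be the rotation of angle $\theta$ in the fibers of $SM$ and $V$ its generator. With $X_\perp:=[X,V]$ and $\kappa$ the Gauss curvature, $(X,X_\perp,V)$ is a frame of $T(SM)$ and $[X,X_\perp]=-\kappa V$. The field $X$ preserves the Liouville measure, which we use to define $L^2$ spaces. We write $\pi_*$ for integration over the fibers. A function decomposes into Fourier modes $w=\sum_{k\in\zz}w_k$ with $Vw_k=ikw_k$, and $Xw_k$ only has modes of degree $k\pm1$, see \cite{GK}. By a Jacobi field we mean a solution of $J''+\kappa J=0$ along a geodesic, and we call it bounded if $\xi=(J,J')$ is bounded. The following criterion is classical \cite{Eb,SaSe}.

\begin{lemm}\label{criterion}
Assume that $\pl M$ is strictly convex and that no geodesic in $K$ carries a non-zero bounded Jacobi field. Then $K$ is hyperbolic, and the same assumptions hold for all nearby metrics.
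\end{lemm}
\begin{proof}
There is $C$ such that $|\xi(t)|\le C\max(|\xi(0)|,|\xi(T)|)$ for $0\le t\le T$ and all Jacobi fields over $K$. Otherwise, moving the origin of time to a maximum point of $|\xi|$, normalizing and passing to a limit would give a non-zero bounded field. As $\xi(0)\mapsto\xi(T)$ has determinant $1$, on each geodesic of $K$ there is a field with $|\xi(0)|=1\ge|\xi(T)|$. Letting $T\to\infty$, the space $E_s$ of fields bounded on $\rr^+$ is non-zero. So is the space $E_u$ of fields bounded on $\rr^-$, and these two spaces are therefore transverse lines. The same limiting argument shows first that fields in $E_s$ tend to $0$, so that $|\xi(t)|\le C|\xi(0)|$ for $t\geq 0$, and then that $|\xi(T)|\le\demi|\xi(0)|$ for some uniform $T$. Thus $E_s$ is closed, hence continuous, and exponentially contracted; $E_u$ is treated in the same way. Finally, if $g_n\to g$ and each $g_n$ has a bounded field with $\demi\le|\xi(0)|\le\sup|\xi|=1$ on a trapped geodesic, a subsequence converges to such a field for $g$.
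\end{proof}

\subsection{The boundary of a bulb}\label{collar}
Let $N$ be a bulb. We may assume that $U$ is a disk with isothermal coordinates. Choose $y\in C^\infty(U)$ with $N^\circ=\{y>0\}$ and $N=\{y\ge0\}$, equal near $\pl N$ to $e^{Cd}-1$, where $d$ is the signed distance to $\pl N$ and $C$ is large. Let $p:=Xy$. By concavity, there are $y_0,c_1>0$ such that $\{y\ge-y_0\}$ is compact and
\begin{equation}\label{convex}
Xp\ge c_1\quad\textrm{on }\{|y|\le y_0\}.
\end{equation}
We fix $\tau>0$ such that $\tau|p|\le y_0/4$ on this set.

\begin{lemm}\label{open}
There is a compact subset of $N^\circ$ which meets all maximal geodesics of $N^\circ$. Moreover $N$ is a bulb for all metrics close enough to $g$.
\end{lemm}
\begin{proof}
Starting from a point with $0<y\le y_0/4$, follow the geodesic during time $\tau$ in a direction where $p\ge0$. By \eqref{convex} it stays in $N^\circ$ and reaches $\{y\ge c_1\tau^2/2\}$. This gives the compact set, which can be taken the same for all nearby metrics. If $g_n\to g$ and $\gamma_n$ are maximal $g_n$-geodesics of $N^\circ$, we may thus assume that $\dot\gamma_n(0)\to v\in SN^\circ$. On the geodesic of $v$ there is a compact segment, contained in $N^\circ$ and containing $\pi(v)$, in the interior of which a Jacobi field has two simple zeros. The same then holds for $\gamma_n$ if $n$ is large.
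\end{proof}

\subsection{Tame maps}\label{tame}
We use the terminology of Hamilton \cite{Ha}. If $A$ is a compact domain with smooth boundary, the space $C_A^\infty$ of smooth functions supported in $A$ is a tame Fr\'echet space, which we grade by the Sobolev norms $\|\cdot\|_s$, $s\in\nn$. The same holds for sections of a vector bundle and for direct summands \cite[II.1.3]{Ha}. Nonlinear differential operators, composition, inversion of diffeomorphisms and flows of vector fields over bounded times are smooth tame maps. We need two theorems from \cite{Ha}.

(H1) If a smooth tame family of linear isomorphisms has a continuous and tame family of inverses, the latter is smooth tame \cite[Th. II.3.1.1]{Ha}.

(H2) Let $\mc{P}$ be a smooth tame map between tame spaces, defined near $0$, with $\mc{P}(0)=0$. If $d\mc{P}$ has a smooth tame family of right inverses near $0$, then $\mc{P}$ has a smooth right inverse defined near $0$ and mapping $0$ to $0$ \cite[Th. III.1.1.3]{Ha}.

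\section{The transport equation on a bulb}
\subsection{Holomorphic first integrals}
We begin with the Liouville theorem which removes all obstructions.

\begin{prop}\label{liouville}
Let $w\in L^2(SN)$ be real valued and even, with $Xw=0$ in $SN^\circ$ and $w_0=0$. Then $w=0$.
\end{prop}
\begin{proof}
Let $w_+=\sum_{k\ge2}w_k$, so that $w=w_++\overline{w_+}$. The modes of $Xw_+$ have positive degree and those of $X\overline{w_+}$ have negative degree, hence $Xw_+=0$. It suffices to show that the space $\mc{O}$ of $F\in L^2_{\rm loc}(SN^\circ)$ with $XF=0$ and $F_k=0$ for all $k\le0$ is trivial.

We first prove that each $F\in\mc{O}$ is smooth (compare with the wave-front analysis in \cite{BLP}). In coordinates $(x,\theta)$ and for a cutoff $\chi(x)$, the Fourier transform of $\chi F$ on $\rr^2\x\zz$ vanishes for $k<0$. Thus ${\rm WF}(F)\subset\{\xi;\ \xi(V)\ge0\}$. Since $XF=0$, the set ${\rm WF}(F)$ is contained in $\{\xi(X)=0\}$ and invariant under the lifted flow $\xi_t=(d\varphi_t^{-1})^T\xi$ as long as the orbit stays in $SN^\circ$. For $\xi\in{\rm WF}(F)$, the commutation relations show that $J(t)=\xi_t(V)$ is a non-zero Jacobi field, and it is non-negative on a maximal geodesic of $N^\circ$. But by \eqref{bulb} and Sturm's theorem, $J$ vanishes at some point of this geodesic, and it changes sign there. So ${\rm WF}(F)=\emptyset$.

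By Lemma \ref{open}, each $F\in\mc{O}$ takes all its values on a fixed compact subset of $SN^\circ$. Thus $\mc{O}$ is a Banach space for the supremum norm, and by the closed graph theorem it embeds continuously in $C^\infty(SN^\circ)$. Its unit ball is then compact by Ascoli's theorem, so $\dim\mc{O}<\infty$. On the other hand $\mc{O}$ is closed under products. If $F\ne0$ has lowest mode $F_k$, then $F^n$ has lowest mode $F_k^n$, of degree $nk$. As $k\ge1$, the powers of $F$ would be linearly independent.
\end{proof}

\subsection{Choice of the support}\label{support}
To apply (H2) we need $u$ and $h$ to be supported in the same set. The set $SN$ is not convenient because of the vectors tangent to $\pl N$, so we enlarge it in such a way that its boundary is invariant near those vectors.

If $|y(v)|<y_0/2$ and $|p(v)|<c_1\tau$, then by \eqref{convex} there is a unique $|t|<\tau$ with $p(\varphi_t(v))=0$. Let $y_*(v)=y(\varphi_t(v))$. This function is smooth and even, with $Xy_*=0$ and $0\le y-y_*\le p^2/2c_1$. For small $p_0>0$, take an even function $\chi\in C_c^\infty((-3p_0,3p_0))$, equal to $1$ on $[-2p_0,2p_0]$ and non-increasing on $\rr^+$. On $\{|y|<y_0/2\}$ we set $\Psi=y-\chi(p)(y-y_*)$. Then
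\begin{equation}\label{XPsi}
X\Psi=(1-\chi(p))p-\chi'(p)(Xp)(y-y_*)\ge0\quad\textrm{if }p\ge-2p_0 .
\end{equation}
Choose $\delta\in(5p_0^2/c_1,6p_0^2/c_1)$ such that $-\delta$ is a regular value of $\Psi$, and define
\[A:=SN\cup\{\Psi\ge-\delta\}.\]
This is a compact domain of $SU$ with smooth boundary, invariant under $v\mapsto-v$, with $SN\subset A^\circ$ and $y\ge-\delta$ on $A$. Let $\mc{E}_\ev,\mc{E}_\od$ be the spaces of real even and odd functions in $C_A^\infty$, and $\mc{F}$ the space of real functions in $C_N^\infty$.

We shall consider real operators $L=Y+\nu$, with $Y$ a vector field and $\nu$ a function, which exchange even and odd functions and are such that the coefficients of $L-X$ belong to $C_A^\infty$. Let $\|L\|_s$ be $1$ plus the $C^s$ norm of these coefficients. We always take $L$ in a small $C^d$-neighborhood of $X$, where $d$ may increase and the neighborhood may shrink finitely many times. Our goal is to invert on the right
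\[D_L:\mc{E}_\od\x\mc{F}\to\mc{E}_\ev,\qquad D_L(u,f)=Lu-\pi^*f.\]
We say that a family of linear operators $T_L$ has \emph{order $-m$} if $(L,h)\mapsto T_Lh$ is smooth tame and
\begin{equation}\label{order}
\|T_Lh\|_{s+m}\le C_s(\|h\|_s+\|L\|_{s+d}\|h\|_0),\qquad s\in\nn .
\end{equation}
Orders add under composition. By the Leibniz rule and interpolation, multiplication by a function and composition with a diffeomorphism have order $0$ when these depend on $L$ in a smooth tame way. In particular this applies, for bounded $t$, to $e^{tL}h=\exp(\int_0^t\nu\circ\psi_{t'}\,dt')\,h\circ\psi_t$, where $\psi_t$ is the flow of $Y$.

If $h_1,h_2$ are obtained linearly from a function $h$, we write $h_1\equiv h_2$ when $h_1-h_2=Lu$, where $u\in C_A^\infty$ is linear in $h$ and smooth tame in $(L,h)$. For instance
\begin{equation}\label{move}
e^{tL}h-h=L\int_0^te^{t'L}h\,dt',
\end{equation}
so that $e^{tL}h\equiv h$ provided all the $e^{t'L}h$ are supported in $A$.

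\begin{lemm}\label{push}
If $p_0$ is small, there is a family $Q_L$ of order $0$ on $C_A^\infty$ such that $Q_Lh\equiv h$ and $Q_Lh$ is supported in $\{y\ge\delta/2\}$.
\end{lemm}
\begin{proof}
Let $v\in A$ with $y(v)\le\delta$ and $p(v)\ge-p_0$. For $0\le t\le\tau$, the orbit $\psi_t(v)$ stays in $\{|y|<y_0/2\}$ and $p$ increases along it. Since $Y=X$ outside $A$, \eqref{XPsi} shows that it cannot leave $A$. If $p_0$ is small we have $y(\varphi_\tau(v))\ge-\delta-p_0\tau+c_1\tau^2/2>2\delta$, hence $y(\psi_\tau(v))>\delta$. The same holds in negative time when $p(v)\le p_0$. Take a partition of unity $1=\chi_0+\chi_++\chi_-$ on $A$, with $\chi_0$ supported in $\{y\ge\delta/2\}$ and $\chi_\pm$ in $\{y\le\delta,\ \pm p\ge-p_0\}$. By \eqref{move} we can set $Q_Lh=\chi_0h+e^{-\tau L}(\chi_+h)+e^{\tau L}(\chi_-h)$.
\end{proof}

\subsection{The parametrix}
\begin{prop}\label{parametrix}
There are a smooth tame family of linear maps $B_L:\mc{E}_\ev\to\mc{E}_\od\x\mc{F}$ and a family $W_L$ of order $-1$ on $\mc{E}_\ev$ such that
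\[D_LB_L={\rm Id}-W_L.\]
The second component of $B_Lh$ is supported in a fixed compact set $N_0\subset N^\circ$.
\end{prop}
\begin{proof}
We will show that each $v_0\in SN^\circ$ has a neighborhood such that, for $h$ supported in it,
\begin{equation}\label{local}
h\equiv h'+W'_Lh,\qquad h'_\ev=\pi^*f,
\end{equation}
where $W'_L$ has order $-1$, and $f$ is linear in $h$, smooth tame in $(L,h)$ and supported in a fixed compact subset of $N^\circ$. The proposition follows from this by Lemma \ref{push} and a finite partition of unity on $\{y\ge\delta/2\}$, after taking even parts, since $(Lu)_\ev=Lu_\od$.

\emph{Step 1: coordinates along the orbit.} Choose a bounded open interval $I$ containing $0$ and two conjugate times $t_1<t_2$ of the geodesic of $v_0$, with $\varphi_t(v_0)\in SN^\circ$ for $t\in\overline I$. Let $\Sigma$ be a small disk transverse to $X$, with coordinates $z\in\rr^2$ centered at $v_0$. The map $\Theta(z,t)=\psi_t(z)$ is a local diffeomorphism from $\Sigma\x I$ into $SN^\circ$. In these coordinates $L=\omega^{-1}\pl_t\,\omega$, with $\omega=\exp\int_0^t\nu$. Denote by $\Theta_*$ the sum over preimages, and fix $\beta\in C_c^\infty(I)$ supported close to $0$ with $\int\beta=1$. Integrating in $t$, we find for $G$ supported in a fixed compact subset of $\Sigma\x I$
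\begin{equation}\label{reduce}
\Theta_*G\equiv\Theta_*(\beta\omega^{-1}[G]),\qquad [G](z):=\int_I(\omega G)(z,t)\,dt.
\end{equation}

Let $\Gamma(z,t)\in\rr^2$ be the $z$-component of $V$. Since $Y,V,[Y,V]$ are independent, so are $\Gamma$ and $\pl_t\Gamma$. A continuous argument $\alpha(z,t)$ of $\Gamma$ therefore satisfies $\pl_t\alpha\ne0$. When $L=X$, the vectors $\Gamma(0,t_1)$ and $\Gamma(0,t_2)$ are parallel, thus $\alpha(0,I)$ has length greater than $\pi$. We can then find finitely many short open intervals $I_k\Subset I$ and functions $\zeta_k\in C_c^\infty(\alpha(0,I_k))$ with
\[\sum_k\sum_{n\in\zz}\zeta_k(\cdot+n\pi)=1.\]
If $\Sigma$ is small and $L$ is close to $X$, then $\Theta$ is an embedding on each $\Sigma\x I_k$, and the support of $\zeta_k(\alpha(z,\cdot))$ lies in a fixed compact subset of $I_k$. Fix $\chi_1\in C_c^\infty(\Sigma)$ equal to $1$ near $0$. If $h$ is supported close enough to $v_0$, we view it as a function of $(z,t)$ supported near $(0,0)$. Then $\phi:=[h]$ satisfies $\chi_1\phi=\phi$, and $h\mapsto\phi$ has order $0$. We define
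\[q=\frac{|D_z|\phi}{2\pi},\qquad \rho_k=\chi_1\,\zeta_k(\alpha)\,|\pl_t\alpha|\,|\Gamma|\,\omega^{-1},\qquad G_k=\Theta_*(\rho_kq),\qquad f=\demi\sum_k\pi_*G_k.\]
Let $\chi_2(\theta)$ be a cutoff on $\rr/2\pi\zz$ equal to $1$ near $0$ and with small support, and let $\chi_3(\theta)=1-\chi_2(\theta)-\chi_2(\theta+\pi)$. Writing $T_jG=\int\chi_j(\theta)\,G\circ R_\theta\,d\theta$, we have
\[\pi^*f=h'_\ev,\qquad h':=\sum_k(T_2G_k+\demi T_3G_k).\]

\emph{Step 2: transverse directions.} By \eqref{move}, $T_3G_k\equiv\int\beta(t)e^{tL}T_3G_k\,dt$. The value of this function at $v$ is an integral in $(t,\theta)$ of $q(z(R_\theta\psi_t(v)))$ against a smooth weight. On the support of $\chi_3$ we have $\sin\theta\ne0$, so that $Y$, $V$ and $(R_\theta)_*Y$ are independent. Hence $(t,\theta)\mapsto z(R_\theta\psi_t(v))$ is a local diffeomorphism. After a partition of unity and a change of variables, we obtain an operator acting on $q$ with a smooth compactly supported kernel, which is smooth tame in $L$. As a function of $h$, this term has order $-1$.

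\emph{Step 3: nearly parallel directions.} If the support of $\chi_2$ is small, $T_2G_k$ is supported in $\Theta(\Sigma\x I_k)$, and we view it as a function on $\Sigma\x I_k$. The $z$-coordinate of $R_\theta(z,t)$ has the form $z+\theta\,\Gamma(z,t,\theta)$, where $\Gamma(z,t,0)=\Gamma(z,t)$. In the integral which defines $[T_2G_k](z)$ we change variables by
\[(t,\theta)\mapsto(\alpha,r)=\big(\arg\Gamma(z,t,\theta),\,\theta|\Gamma(z,t,\theta)|\big).\]
This is an embedding for small $\theta$, with Jacobian $|\pl_t\alpha||\Gamma|$ at $\theta=0$. Summing over $k$ and identifying $(\alpha+\pi,r)$ with $(\alpha,-r)$, we get
\[\mc{N}q(z):=\sum_k[T_2G_k](z)=\int_0^{2\pi}\!\!\int_0^\infty b(z,r,\alpha)\,q(z+re^{i\alpha})\,dr\,d\alpha,\]
where $b$ is smooth up to $r=0$, compactly supported and smooth tame in $L$. By our choice of $\rho_k$, we have $b(z,0,\alpha)=\chi_1(z)$. Write $b=\chi_1(z)\chi_4(r)+rb_1$, with $\chi_4$ a cutoff equal to $1$ near $0$. The Fourier transform of $\chi_4(|z|)/|z|$ is bounded, and equal to $2\pi/|\zeta|+O(|\zeta|^{-\infty})$ at infinity. The first term thus contributes $\phi$ plus a fixed smoothing operator applied to $\phi$.

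For the second term, expand $b_1$ in Fourier series in $z$ on a large square. The coefficient of $e^{il\cdot z}$ is a convolution kernel $b_{1,l}(z')$ with fixed compact support and
\[|\pl^jb_{1,l}(z')|\le C_n\|b_1\|_{C^{n+3}}\langle l\rangle^{-n}|z'|^{-|j|},\qquad |j|\le3,\ n\in\nn .\]
A dyadic decomposition in $|z'|$ gives $|\widehat{b_{1,l}}(\zeta)|\le C_n\|b_1\|_{C^{n+3}}\langle l\rangle^{-n}\langle\zeta\rangle^{-2}$. We also have $\|e^{il\cdot z}F\|_{s+1}\le C_s(\|F\|_{s+1}+\langle l\rangle^{s+1}\|F\|_0)$. Summing over $l$, the $H^{s+1}$ norm of the second term is at most $C_s(\|b_1\|_{C^6}\|\phi\|_s+\|b_1\|_{C^{s+7}}\|\phi\|_0)$. So $\phi\mapsto\phi-\mc{N}q$ has order $-1$.

By \eqref{reduce}, we conclude that \eqref{local} holds with
\[W'_Lh=\Theta_*\big(\beta\omega^{-1}(\phi-\mc{N}q)\big)-\demi\sum_k\int\beta(t)e^{tL}T_3G_k\,dt.\qedhere\]
\end{proof}

\subsection{The right inverse}
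\begin{prop}\label{inverse}
For $L$ near $X$, the maps $D_L$ have a smooth tame family of right inverses $G_L$. The projection of $\ker D_X$ to $\mc{F}$ is infinite dimensional.
\end{prop}
\begin{proof}
By \eqref{order}, $W_L$ extends to a compact operator on $L^2_\ev(A)$, and $({\rm Id}-W_L)h\in\mc{E}_\ev$ implies $h\in\mc{E}_\ev$. The range of $D_X$ contains $({\rm Id}-W_X)\mc{E}_\ev$, which is the orthogonal in $\mc{E}_\ev$ of a finite dimensional subspace of $L^2_\ev(A)$. If $D_X$ were not onto, some non-zero $w\in L^2_\ev(A)$ would thus be orthogonal to its range. Then $w$ is orthogonal to $XC_A^\infty$, by parity, and $w_0=0$ on $N$. Proposition \ref{liouville} gives $w=0$ on $SN$, and Lemma \ref{push} gives $\langle w,h\rangle=\langle w,Q_Xh\rangle=0$ for all $h\in C_A^\infty$. This contradiction shows that $D_X$ is onto.

Let $(h_j)_{j\le m}$ be an orthonormal basis of $\ker({\rm Id}-W_X)$. As the index is $0$, we can choose $(u_j,f_j)_{j\le m}$ such that the $D_X(u_j,f_j)$ span a complement of the range of ${\rm Id}-W_X$. Set
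\[\tilde B_Lh=B_Lh+\sum_j\langle h,h_j\rangle(u_j,f_j).\]
Then $D_L\tilde B_L={\rm Id}-\tilde W_L$, where $\tilde W_L$ has order $-1$ and ${\rm Id}-\tilde W_X$ is invertible on $L^2_\ev(A)$.

We claim that $\|h\|_0\le C\|({\rm Id}-\tilde W_L)h\|_0$ uniformly for $L$ near $X$. If not, there are $L_n\to X$ and unit vectors $h_n$ with $h_n-\tilde W_{L_n}h_n\to0$. Since $\tilde W_{L_n}h_n$ is bounded in $H^1$, a subsequence of $h_n$ converges in $L^2$. As $\tilde W_{L_n}\to\tilde W_X$ strongly, its limit lies in $\ker({\rm Id}-\tilde W_X)$, which is impossible.

Thus ${\rm Id}-\tilde W_L$ is invertible on $L^2_\ev(A)$, and hence on $\mc{E}_\ev$. If $h=h'+\tilde W_Lh$, then \eqref{order} and induction on $s$ give $\|h\|_s\le C_s(\|h'\|_s+\|L\|_{s+d}\|h'\|_0)$. The family of inverses is therefore tame. It is continuous by these bounds, Rellich's theorem and uniqueness of the solution. By (H1), $G_L=\tilde B_L({\rm Id}-\tilde W_L)^{-1}$ is smooth tame.

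Finally, let $\Omega\subset N^\circ\setminus N_0$ be an open disk. For $\phi\in C_c^\infty(\Omega)$, write $G_X\pi^*\phi=(u,f)$. Then $(u,f+\phi)\in\ker D_X$, and $f|_\Omega$ lies in the span of the $f_j|_\Omega$. The map $\phi\mapsto f+\phi$ thus has finite dimensional kernel.
\end{proof}

This proves part 1) of Theorem \ref{flex}.

\section{Deformations with conjugate flows}
We now prove part 2) of Theorem \ref{flex}. We use the coordinates $x$ on $U$, write $H_g(x,\eta)=|\eta|_g$ for the norm of a covector, and identify $SU$ with $\{H_g=1\}$. For $u\in\mc{E}_\od$, let $\hat u(x,\eta)$ be its extension which is positively homogeneous of degree $1$. For small $u$ and $k$, define
\[\mc{P}(u,f,k)=\log H_{g+k}(x,\eta+\pl_x\hat u)-\log H_g(x+\pl_\eta\hat u,\eta)-f(x).\]
This function is homogeneous of degree $0$ and vanishes outside $A$. It is even, because $\pl_x\hat u$ is odd and $\pl_\eta\hat u$ is even. Thus $\mc{P}$ is a nonlinear differential operator with values in $\mc{E}_\ev$, and $\mc{P}(0)=0$. Its derivative in $(u,f)$ is $D_L$, where
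\[L\dot u=(\pl_\eta\log H_{g+k})(x,\eta+\pl_x\hat u)\cdot\pl_x\hat{\dot u}-(\pl_x\log H_g)(x+\pl_\eta\hat u,\eta)\cdot\pl_\eta\hat{\dot u}.\]
The operator $L$ is of the type considered in Section \ref{support}. It is smooth tame in $(u,k)$ and equals $X$ when $(u,k)=0$.

By Proposition \ref{inverse} there are $e_1,\dots,e_n\in\ker D_X$ whose components $\phi_1,\dots,\phi_n\in\mc{F}$ are orthonormal in $L^2(M)$. Let $\Lambda(u,f)=(\langle f,\phi_j\rangle)_j\in\rr^n$. The elements $e_j-G_LD_Le_j$ belong to $\ker D_L$, and for $L$ near $X$ their images by $\Lambda$ form a basis of $\rr^n$. Correcting $G_L$ by a combination of them gives a smooth tame right inverse of $(D_L,\Lambda)$. The map
\[(u,f,k)\mapsto\big(\mc{P}(u,f,k),\Lambda(u,f),k\big)\]
has a triangular derivative, so it satisfies the assumptions of (H2). We obtain $(u_{k,a},f_{k,a})$, depending smoothly on $(k,a)$ and vanishing at the origin, with $\mc{P}=0$ and $\Lambda=a$. In particular $f_{k,a}$ is injective in $a$.

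For such a solution $(u,f)$, the maps
\[\Pi_1(x,\eta)=(x+\pl_\eta\hat u,\eta),\qquad\Pi_2(x,\eta)=(x,\eta+\pl_x\hat u)\]
are homogeneous, close to the identity, and equal to it outside the cone over $A$. They therefore extend to diffeomorphisms of $T^*M\setminus0$. Euler's identity $\eta\cdot\pl_\eta\hat u=\hat u$ gives
\[\Pi_1^*(\eta\cdot dx)=\eta\cdot dx+d\hat u-\pl_\eta\hat u\cdot d\eta=\Pi_2^*(\eta\cdot dx),\]
so $\Phi=\Pi_2\circ\Pi_1^{-1}$ is symplectic. The equation $\mc{P}=0$ says that $H_{\tilde g}\circ\Phi=H_g$ for $\tilde g=e^{2f}(g+k)$. Hence $\Phi$ conjugates the two geodesic flows, which ends the proof of Theorem \ref{flex}.\qed

\section{Examples with hyperbolic trapped set}
Let us call \emph{core} a compact oriented Riemannian surface $Z$ with non-empty boundary such that
\begin{equation}\label{core}
\begin{split}
&1)\ \textrm{the geodesic segments contained in }Z\textrm{ have bounded length},\\
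&2)\ \textrm{near each component }\{r=0\}\textrm{ of }\pl Z\textrm{, we have }Z=\{r\le0\}\textrm{ and}\\
&\quad\ g=dr^2+a(r)^2ds^2\textrm{ with }a'(0)<0.
\end{split}
\end{equation}
Here $s$ runs over a circle, and $\pl Z$ is strictly concave. By compactness, the first condition is stable under perturbation of the metric. In a metric of the form 2), the Clairaut integral $c=a^2|\dot s|$ is constant along geodesics, and
\begin{equation}\label{clairaut}
\dot r^2=1-c^2/a^2,\qquad\ddot r=c^2a'/a^3.
\end{equation}

\subsection{A core containing a bulb}
\begin{lemm}\label{existence}
Each surface $M$ as in Theorem \ref{main} is diffeomorphic to a core which contains a bulb.
\end{lemm}
\begin{proof}
Let $g_0$ be the round metric of $\sph^2\subset\rr^3$. Choose $\chi\in C^\infty(\rr)$ with $\chi(t)+\chi(-t)=1$ and $\chi(t)=0$ for $t\ge1/4$. Let
\[g_\eps=e^{2\eps\phi}g_0,\qquad\phi=2\chi(x_3)x_1x_3 .\]
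The cap $N=\{x_3\le1/3\}$ is a bulb for $g_0$, since its maximal geodesics are longer than $\pi$. By Lemma \ref{open} it is a bulb for $g_\eps$ if $\eps>0$ is small.

Let us check that $Z_0=\{x_3\le1/2\}$ is a core. Let $S=x_3\pl_{x_1}-x_1\pl_{x_3}$, a Killing field of $g_0$. Along a unit speed geodesic $\gamma$ of $g_\eps$, the bounded quantity $P=g_\eps(\dot\gamma,S)$ satisfies $\dot P=\eps\,S\phi(\gamma)$. If $\gamma([0,2\pi])\subset Z_0$, this segment is $O(\eps)$-close to a great circle $C$ whose unit normal $n$ satisfies $n_3^2\ge3/4-O(\eps)$. The even part of $\phi$ under $x\mapsto-x$ is $x_1x_3$, thus
\[\int_CS\phi=\int_C(x_3^2-x_1^2)=\pi(n_1^2-n_3^2)\le-\frac\pi2+O(\eps).\]
For small $\eps$ we get $P(2\pi)\le P(0)-\eps$, and $\gamma$ leaves $Z_0$ in bounded time.

The metric is round in $\{1/3<x_3<1/2\}$, and removing disjoint small round disks from this annulus gives cores of genus $0$ with any number of boundary components. Take the one with three components, and its cyclic cover of degree $2m+1$ in which the three boundary loops act by $1,1,-2$. This is a core of genus $m$ with three boundary components, and $N$ lifts to it. Removing further small round disks gives the remaining cases.
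\end{proof}

\subsection{Bitangent segments}
We extend each function $a$ smoothly to small $r>0$. The unit vectors tangent to the circles $\{r={\rm const}\}$ near $\pl Z$ form a surface $\mc{S}$, which is transverse to the flow by \eqref{clairaut}. On each component of $\mc{S}$ we use the coordinates $(s,c)$, with $c=a(r)$. The set $\mc{T}$ of vectors tangent to $\pl Z$ is given by $c=c_0:=a(0)$, a constant depending on the component.

We call \emph{link} a geodesic segment of positive length, contained in $Z$, whose initial and final vectors lie in $\mc{T}$. By \eqref{core} and \eqref{clairaut}, the lengths of links are bounded above and below, so links form a compact set. Following the flow along a link defines a local diffeomorphism $(s,c)\mapsto(s',c')$ of $\mc{S}$.

\begin{lemm}\label{generic}
After an arbitrarily small conformal perturbation supported in $Z^\circ$, we have $\pl c'/\pl s\ne0$ for each link, there are finitely many links, and no link starts at the final vector of a link.
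\end{lemm}
\begin{proof}
Let $\gamma$ be a link, tangent to $\pl Z$ at the times $0=t_0<\dots<t_m$. For a nearby initial vector in $\mc{T}$, with coordinate $s$, and a nearby metric, let $c_j$ be the value of $c$ at the crossing with $\mc{S}$ at time near $t_j$, for $1\le j\le m$. Transport the covector $dc$ backwards by the flow from time $t_j$. Its value on $V$ is a non-zero Jacobi field $J_j$ along $\gamma$.

Since $Z$ contains no closed geodesic, $\gamma$ has finitely many self-intersections. We can thus choose a time in $(t_{j-1},t_j)$ at which $J_j\ne0$ and $\gamma$ has no self-intersection. Let $\phi_j\in C_c^\infty(Z^\circ)$ be supported close to the corresponding point, vanish on $\gamma$, and have a normal derivative $\pl_n\phi_j\ge0$ along $\gamma$ which is not identically zero. Consider the metrics $g_b=\exp(2\sum b_j\phi_j)g$. To first order along $\gamma$, the geodesic vector field changes by $\pm\sum b_j(\pl_n\phi_j)V$, so that at $b=0$
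\[\frac{\pl c_j}{\pl b_j}=\pm\int_\gamma J_j\,\pl_n\phi_j\ne0,\qquad\frac{\pl c_i}{\pl b_j}=0\ \textrm{ for }i<j.\]
Hence $(s,b)\mapsto(c_1,\dots,c_m)$ is a submersion near $\gamma$.

We cover the set of links by finitely many such neighborhoods and put all the functions $\phi_j$ in a single family $g_b$. For small $b$, all links of $g_b$ lie in these neighborhoods. By Sard's theorem, for almost every $b$ and in each neighborhood, $c_0$ is a regular value of $s\mapsto c_m$, and the equations $c_j=c_0$, $c_m=c_0$ have no common solution if $0<j<m$. The first property gives $\pl c'/\pl s\ne0$, and finiteness follows. The second says that no link is tangent to $\pl Z$ at an intermediate time, which forbids the concatenation of two links.
\end{proof}

\subsection{Attaching the necks}
For each component of $\pl Z$, choose $\psi\in C^\infty(\rr)$ vanishing on $\rr^-$, with $\psi''>0$ on $(0,\infty)$ and $\psi'(1)=-a'(0)$. For small $\eta>0$, let $M_\eta$ be obtained from $Z$ by attaching the collars
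\begin{equation}\label{neck}
0\le r\le2\eta,\qquad dr^2+a_\eta(r)^2ds^2,\qquad a_\eta(r)=a(r)+\eta\psi(r/\eta).
\end{equation}
As $\eta\to0$, the function $\rho\mapsto(a_\eta(\eta\rho)-c_0)/\eta$ converges in $C^\infty([0,2])$ to $\psi(\rho)+a'(0)\rho$. So $a_\eta$ has a unique critical point $r_\eta\sim\eta$, which is a non-degenerate minimum with value $c_\eta=c_0-O(\eta)$. The boundary of $M_\eta$ is strictly convex, and each \emph{neck} $\{r=r_\eta\}$ is a closed geodesic along which $\kappa<0$.

A geodesic entering $\{r>0\}$ with Clairaut integral $c\in(c_\eta,c_0)$ comes back to $Z$. Let $(s^-,c)$ be the point where it would have crossed $\mc{S}$ if it had been continued with the function $a$ in place of $a_\eta$. Let $(s^+,c)$ be obtained in the same way by continuing backwards the geodesic which re-enters $Z$. By rotational symmetry, $s^+=s^-\pm\Delta_\eta(c)$ for some smooth function $\Delta_\eta$. We show in the Appendix that for each $\theta_0>0$ and all small enough $\eta$,
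\begin{equation}\label{twist}
|\Delta_\eta(c)|\ge\theta_0\ \Longrightarrow\ |\Delta_\eta'(c)|\ge\eta^{-1/2}.
\end{equation}

\begin{prop}\label{hyperbolic}
Let $Z$ be a core satisfying the conclusion of Lemma \ref{generic}. For small $\eta$, no trapped geodesic of $M_\eta$ carries a non-zero bounded Jacobi field.
\end{prop}
\begin{proof}
This is clear for the necks. Let $\gamma$ be another trapped geodesic. By \eqref{clairaut}, it never enters $\{r>r_\eta\}$ and it meets $Z$. By \eqref{core}, it is an alternating sequence of segments in $Z$, of bounded length, and of excursions in $\{r>0\}$. We index the excursions by an interval of $\zz$, which has at least two elements. A first or last excursion, if there is one, is asymptotic to a neck, and the others have finite length. All of them have Clairaut integral $c^i\in[c_\eta,c_0)$.

Since $c_\eta\to c_0$, compactness shows that the segments in $Z$ are uniformly close to links when $\eta\to0$. By Lemma \ref{generic} this has two consequences, with constants independent of $\eta$ and $\gamma$. First, the local map $(s_i^+,c^i)\mapsto(s^-_{i+1},c^{i+1})$ has bounded derivative, and $|\pl c^{i+1}/\pl s_i^+|$ is bounded below. Second, since the initial and final vectors of links form two disjoint finite sets, there is $\theta_0>0$ such that $|\Delta_\eta(c^i)|\ge\theta_0$ for each finite excursion.

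A Jacobi field $J$ along $\gamma$ induces variations $\delta s_i^\pm$ and $\delta c^i$. The first property gives
\begin{equation}\label{ds}
|\delta s_i^+|+|\delta s_{i+1}^-|\le C(|\delta c^i|+|\delta c^{i+1}|).
\end{equation}
For a finite excursion we have $\delta s_i^+-\delta s_i^-=\pm\Delta'_\eta(c^i)\delta c^i$. Combining this with \eqref{twist} and \eqref{ds}, we obtain for small $\eta$
\begin{equation}\label{dc}
|\delta c^i|\le\tfrac14(|\delta c^{i-1}|+|\delta c^{i+1}|).
\end{equation}

Now assume that $J$ is bounded. Up to sign, $\delta c^i$ is the Wronskian of $J$ with the normal component $J_0=\pm a_\eta\dot r$ of the Killing field $\pl_s$. The sequence $(\delta c^i)$ is thus bounded. On an infinite excursion $(J_0,J_0')\to0$, so that $\delta c^i=0$. Taking the supremum in \eqref{dc} shows that all the $\delta c^i$ vanish. By \eqref{ds} so do the $\delta s_i^\pm$, and $J=0$.
\end{proof}

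\subsection{Proof of Theorem \ref{main}}
We take the core of Lemma \ref{existence}, apply Lemma \ref{generic} with a perturbation small enough to keep the bulb $N$, and attach the necks. By Proposition \ref{hyperbolic} and Lemmas \ref{criterion} and \ref{open}, each metric $g$ in a neighborhood of the resulting metric on $M\simeq M_\eta$ has strictly convex boundary and hyperbolic trapped set, and admits $N$ as a bulb. We apply Theorem \ref{flex} with $U\Subset M^\circ$.

If $\pi^*f=Xu$ with $u\in C_c^\infty(SU)$, then $I_0f=0$. This gives 1).

A conjugacy equal to the identity near $\pl SM$ preserves the lens data. An isometry between $e^{2f_{0,a}}g$ and $e^{2f_{0,b}}g$ fixing $\pl M$ is a holomorphic automorphism of $M$ equal to the identity on $\pl M$. It is the identity by unique continuation, so $a=b$. This gives 2).

For 3), let $w\in C^\infty(M)$ be a non-constant $g$-harmonic function and let $\chi\ge0$ be a non-zero element of $C_c^\infty(N^\circ)$. Take $k=t\chi\,dw\otimes dw$ with $t>0$ small, and $\tilde g=e^{2f_{k,0}}(g+k)$. As $dw$ vanishes on no open set,
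\[\int_M|dw|_{\tilde g}^2\,{\rm dvol}_{\tilde g}=\int_M\frac{|dw|_g^2}{(1+t\chi|dw|_g^2)^{1/2}}\,{\rm dvol}_g<\int_M|dw|_g^2\,{\rm dvol}_g.\]
The least Dirichlet energy of an extension of $w|_{\pl M}$ is therefore smaller for $\tilde g$ than for $g$. This quantity is invariant under conformal diffeomorphisms fixing $\pl M$, and the proof is complete.\qed

\appendix
\section{Computation of the twist along a neck}
We prove \eqref{twist}. By \eqref{clairaut}, we have $\Delta_\eta=\vartheta(a_\eta,c)-\vartheta(a,c)$, where
\[\vartheta(a,c)=2\int_0^{r(c)}\frac{c\,dr}{a\sqrt{a^2-c^2}}\]
and $r(c)$ is the first positive solution of $a(r)=c$. Since $a'(0)<0$, the function $\vartheta(a,c)$ is $\sqrt{c_0-c}$ times a smooth function of $c$.

On $[0,r_\eta]$ we use the variable $\sigma\ge0$ defined by $a_\eta^2=c_\eta^2+\eta\sigma^2$. By the convergence stated after \eqref{neck}, the map $r/\eta\mapsto\sigma$ is a diffeomorphism onto an interval $[0,\sigma_\eta]$, and this map and its inverse are bounded in $C^2$ uniformly in $\eta$. Writing $c^2=c_\eta^2+\eta\mu^2$ with $0<\mu<\sigma_\eta$, we get
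\[\vartheta(a_\eta,c)=c\sqrt\eta\,G(\mu),\qquad G(\mu)=\int_\mu^{\sigma_\eta}\frac{B(\sigma)\,d\sigma}{\sqrt{\sigma^2-\mu^2}},\qquad B=\frac{2}{\eta a_\eta}\Big|\frac{dr}{d\sigma}\Big|,\]
where $B$, $1/B$, $B'$, $\sigma_\eta$ and $1/\sigma_\eta$ are uniformly bounded. In particular $G(\mu)\le C(1+|\log\mu|)$. As $\vartheta(a,c)=O(\sqrt\eta)$, the assumption $|\Delta_\eta(c)|\ge\theta_0$ forces $\mu\to0$ when $\eta\to0$, uniformly in $c$. Substituting $\sigma=\mu\cosh t$ and differentiating, we find
\[\mu G'(\mu)=-\frac{\sigma_\eta B(\sigma_\eta)}{\sqrt{\sigma_\eta^2-\mu^2}}+\int_\mu^{\sigma_\eta}\frac{\sigma B'(\sigma)\,d\sigma}{\sqrt{\sigma^2-\mu^2}}=-B(0)+O(\mu).\]
Finally $d\mu/dc=c/(\eta\mu)$, and $\pl_c\vartheta(a,c)=O(\eta^{-1/2})$ because $c_0^2-c^2=\eta(\sigma_\eta^2-\mu^2)\ge\eta/C$. Therefore
\[\sqrt\eta\,\Delta_\eta'(c)=-\frac{c^2B(0)+O(\mu)}{\mu^2}+O(1+|\log\mu|),\]
which tends to $-\infty$ as $\eta\to0$. This proves \eqref{twist}.

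\end{document}
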